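\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\rhot{\widetilde\rho}
\newcommand\Ecal{\mathcal E}
\newcommand\Dcal{\mathcal D}
\newcommand\Kcal{\mathcal K}
\newcommand\Mcal{\mathcal M}
\newcommand\Ncal{\mathcal N}
\newcommand\Ocal{\mathcal O}
\newcommand\Pcal{\mathcal P}
\newcommand\Vcal{\mathcal V}
\newcommand\bb{\mathsf b}
\newcommand\cc{\mathsf c}
\newcommand\kk{\mathsf k}
\newcommand\dd{\mathbf d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Relativistic fluid flows with vacuum]{Sharp a priori estimates and global expansion for relativistic fluid flows with vacuum}
\author{Claude}
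\date{Autonomous unpublished manuscript}
\keywords{Relativistic fluid, physical vacuum, weighted energy, global solution, norm inflation, non-relativistic limit}

\begin{abstract}
We consider a relativistic gas, not necessarily isentropic, with a physical vacuum boundary. For every adiabatic exponent $\gamma=1+1/\alpha>1$, we establish a priori estimates, local existence, and uniqueness, uniformly in the light speed, in weighted Sobolev spaces of any integer order $n>\alpha+5$. We show that this fails for $\alpha+3\le n<\alpha+5$. The estimates remain effective for infinite time. They yield global expanding solutions without symmetry, the stability of such solutions, and the non-relativistic limit with a rate that is uniform in time.
\end{abstract}
\maketitle

\section{Introduction}

The motion of a perfect fluid in Minkowski spacetime is governed by the system
\begin{equation}\label{Euler}
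\begin{aligned}
&\del_t(\rhot-\eps^2p)+\dv(\rhot\,u)=0,\\
&\del_t(\rhot\,u)+\dv(\rhot\,u\otimes u)+\nabla p=0,\\
&\del_ts+u\cdot\nabla s=0,
\end{aligned}
\qquad\qquad \rhot:=\frac{\rho+\eps^2p}{1-\eps^2|u|^2},
\end{equation}
for the density $\rho\geq0$, the velocity $u$, and the entropy $s$, which depend on $t\ge0$ and $x\in\RR^3$. Here $p=p(\rho,s)$ is the pressure, $1/\eps$ is the light speed, and $\eps|u|<1$. We take $\eps\in[0,1]$, the value $\eps=0$ giving the classical Euler equations. The gas occupies a bounded domain $\Omega_t$ which moves with it. At low density $p$ behaves like $\rho^\gamma$ with $\gamma=1+1/\alpha$, and the sound speed $c_s$ obeys the physical vacuum condition
\begin{equation}\label{PV}
c_s^2\approx\dist(x,\del\Omega_t).
\end{equation}

We first recall what is known for $\eps=0$. Local existence is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} built an Eulerian theory in weighted spaces of any real order $n>\alpha+5$, and Liu and Luo \cite{LL} treated variable entropy. Avadanei \cite{Av} studied the limits of Strichartz estimates as a means of lowering this threshold for irrotational flows. The stabilizing effect of expansion goes back to Serre \cite{Se} and Grassin \cite{Gr}. Under \eqref{PV}, global solutions are known near the affine motions of Sideris \cite{Si,HJ,SS,RHJ}, and for small densities and $u_0(x)$ close to $x$ \cite{PHJ}.

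For barotropic relativistic fluids, Jang, LeFloch, and Masmoudi \cite{JLM} obtained local a priori estimates with at least $2\alpha+9$ derivatives; see also Had\v zi\'c, Shkoller, and Speck \cite{HSS}. Existence and the limit $\eps\to0$ were left open in \cite{JLM}. For $p=\rho^\gamma$ and $\eps=1$, Disconzi, Ifrim, and Tataru \cite{DIT} then proved local well-posedness for $n>\alpha+5$. In the same setting, Disconzi, Hu, and Luo \cite{DHL} recently constructed global solutions, assuming spherical symmetry, small density, and $\gamma\le5/3$. For the ideal gas with variable entropy, Luczak \cite{Lu} derived estimates for the linearized equations. Li, Mai, and Marcati \cite{LMM} justified the non-relativistic limit for short times in cylindrical symmetry.

In the present article we prove the following, for all $\gamma>1$, with variable entropy and no symmetry, and for equations of state which include those of \cite{JLM,DIT} and the ideal gas.
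\begin{itemize}
\item A priori estimates, existence, and uniqueness hold uniformly in $\eps$ at every integer order $n>\alpha+5$ (Theorem~\ref{T1}).
\item The threshold $\alpha+5$ cannot be lowered, even for isentropic flows and even for $\eps=0$ (Theorem~\ref{T2}). The endpoint $n=\alpha+5$ is left undecided.
\item A gas of small density expands globally whenever its free streaming does not focus. Every expanding solution, of any size, is stable under perturbations of the data and of $\eps$ (Theorem~\ref{T3}).
\item The non-relativistic limit holds at the rate $\eps^2$, and does so uniformly for $0\le t<\infty$ for expanding flows (Theorem~\ref{T4}).
\end{itemize}

Our velocity variable, function spaces, and control norm are adapted from \cite{IT,DIT}, and the rule that each derivative raises the power of the weight comes from \cite{JM}. Two further ingredients drive the proofs. The first is an energy made of plain Cartesian derivatives, in which the gradient and the divergence of the velocity enter in the ratio $\alpha:n$. It requires neither vorticity estimates nor elliptic estimates. The second is an approximation in which the gas slowly evaporates. The boundary then becomes an outflow boundary, and the classical hyperbolic theory applies.

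Section~\ref{S2} contains the reformulation of the equations. The main results are stated and proved in Section~\ref{S3}. Section~\ref{S4} deals with the non-relativistic limit and with the remaining questions.

\section{First-order formulation for relativistic fluid flows}\label{S2}

\subsection{Equations of state}

Fix $\alpha>0$ and set $\kappa:=1/\alpha=\gamma-1$. We parametrize the equation of state by a variable $q\ge0$:
\begin{equation}\label{EOS}
p=\frac{q^{\alpha+1}}{\alpha+1},\qquad \rho=q^\alpha\,\omega(\eps^2q,s),
\end{equation}
where $\omega$ is any smooth positive function on $[0,\infty)\times\RR$. This covers the law $p=\rho^\gamma$, the law $\rho=p^{1/\gamma}+\eps^2p$ of \cite{JLM}, and the ideal gas $\rho=(e^{-s}p)^{1/\gamma}+\alpha\eps^2p$. The sound speed is given by $c_s^2=q/(\alpha\omega+\eps^2q\,\del_1\omega)$. It is real and below the light speed on the set
$$
\Ocal:=\big\{(\eps,q,v,s)\in[0,1]\times[0,\infty)\times\RR^3\times\RR:\ \eps|v|<1,\ \ \alpha\omega+\eps^2q\,\del_1\omega>\eps^2q\big\}.
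$$

\subsection{The number density and the modified velocity}

Let $D_t:=\del_t+u\cdot\nabla$ and $\Gamma:=(1-\eps^2|u|^2)^{-1/2}$. The quotient $a:=q^\alpha/(\rho+\eps^2p)$ is a smooth positive function of $(\eps^2q,s)$. We define
$$
f:=\exp\int_0^{\eps^2q}a(h,s)\,dh,\qquad \chi:=f\Gamma u,\qquad g:=\frac{\rhot}{f\Gamma}=q^\alpha g_1,\qquad g_1:=\frac{\Gamma}{af}.
$$
When $D_ts=0$ and $q>0$, the first two equations in \eqref{Euler} are equivalent to
\begin{equation}\label{gchi}
\del_tg+\dv(gu)=0,\qquad D_t\chi+af\,\Gamma^{-1}\nabla q=0.
\end{equation}
Indeed, both systems have the form
$$
\del_t\rhot+\dv(\rhot u)=\Lambda,\qquad \rhot D_tu+\nabla p+\Lambda u=0,
$$
with $\Lambda=\eps^2\del_tp$ for the former and $\Lambda=\rhot D_t\log(f\Gamma)$ for the latter. In either case
$$
\Gamma^{-2}\rhot\,D_t\log(f\Gamma)=\eps^2(D_tp+\rhot\,u\cdot D_tu)=\eps^2\del_tp-\eps^2|u|^2\Lambda,
$$
so that the two values of $\Lambda$ agree.

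From $(f\Gamma)^2=f^2+\eps^2|\chi|^2$ and the equation for $\chi$ we obtain
\begin{align*}
D_t\log g&=a(c_s^{-2}-\eps^2)D_tq+\eps^2a\Gamma^{-2}(D_tq-u\cdot\nabla q),\\
\dv u&=(f\Gamma)^{-1}(I-\eps^2u\otimes u):\nabla\chi-\Gamma^{-2}u\cdot\big(\eps^2a\nabla q+\del_s(\log f)\nabla s\big).
\end{align*}
We now take $v:=\chi(1+\eps^2|\chi|^2)^{-1/2}$ as the unknown, and let $W:=\del v/\del\chi$. For fixed $(q,s)$, the map $u\mapsto v$ is a diffeomorphism of $\{\eps|u|<1\}$. Put
$$
a_*:=\frac{\alpha c_s^2}{qa(1-\eps^4c_s^2|u|^2)},\qquad K:=\frac{a_*}{f\Gamma}(I-\eps^2u\otimes u)W^{-1},\qquad M:=\frac{af}{\Gamma}W.
$$
When $\eps^2q=0$ we have $f=a_*=1$, $u=v$, and $K=I$. Hence we can write
$$
u=v+q\cc,\qquad K=I+qK_1,\qquad -a_*\Gamma^{-2}\del_s(\log f)\,u=q\kk,
$$
with smooth $\cc,K_1,\kk$. We also set $\bb:=-2\eps^2aa_*\Gamma^{-2}u$. Multiplying $D_t\log g+\dv u=0$ by $\kappa qa_*$, we arrive at
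\begin{equation}\label{qv}
D_tq+\kappa q\big(K^i_j\del_iv^j+q\kk\cdot\nabla s+\bb\cdot\nabla q\big)=0,\qquad D_tv+M\nabla q=0.
\end{equation}

\subsection{The Euler equations in expanding coordinates}

Given $\delta\in(0,1]$, we introduce
$$
\tau:=\log(1+t),\quad y:=\frac{x}{1+t},\quad \sigma:=\delta e^{-3\kappa\tau},\quad r:=\frac q\sigma,\quad z:=v-y,
$$
and $U:=(q,v,s)=(\sigma r,y+z,s)$. From now on $\nabla$ is the gradient in $y$, and $\Omega=\Omega(\tau)$ is the fluid domain in this variable. Substitution in \eqref{qv} gives the following statement.

\begin{proposition}
For $C^1$ flows with $q>0$ and $(\eps,U)\in\Ocal$, the system \eqref{Euler}, \eqref{EOS} is equivalent to
\begin{equation}\label{sys}
Dr+\kappa r\Theta=0,\qquad Dz+z+\sigma M\nabla r+\sigma r\cc=0,\qquad Ds=0,
\end{equation}
where $D:=\del_\tau+\xi\cdot\nabla$ and
$$
\xi:=z+\sigma r\cc,\qquad \Theta:=\dv z+\sigma\big(r(K_1)^i_j\del_iv^j+r\kk\cdot\nabla s+\bb\cdot\nabla r\big).
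$$
The coefficients are smooth functions of $(\eps^2,U)$, and $\bb,\cc,\kk,K_1$ vanish for $\eps=0$. The matrix $G:=KM$ is symmetric and positive definite.
\end{proposition}

Let $\eta(t,x)$ be the flow map of $u$. Then $Y:=\eta/(1+t)$ is the flow map of $\xi$, and the conservation of $g$ reads
\begin{equation}\label{mass}
(r^\alpha g_1)\circ Y\,\det\nabla Y=(r^\alpha g_1)|_{\tau=0}.
\end{equation}

\section{The free boundary problem}\label{S3}

\subsection{Main results}

A \emph{profile} is a function $w\in C^1(\RR^3)$, equal to $-1$ outside a bounded set, such that $\{w>0\}$ is non-empty and connected and $\nabla w\ne0$ on $\{w=0\}$. A pair $(\Omega,r)$ has \emph{level} $\lambda\geq0$ if $\Omega$ is non-empty, open, and bounded, $r\in C^1(\overline\Omega)$, $r>\lambda$ in $\Omega$, and $r=\lambda$ on $\del\Omega$. Positive levels occur only in our approximations. We set
$$
\dd(r,w):=\lambda+\|r-w\|_{C^1(\Omega)}.
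$$
In Section~\ref{SH} we attach a number $\vartheta(w)>0$ to each profile. Finitely many profiles and a compact set $\Kcal\subset\Ocal$ determine a \emph{class} $\Ncal$ through the conditions
$$
\dd(r,w)\le\vartheta(w)\ \text{ for one of the profiles},\qquad (\eps,U)\in\Kcal\ \text{ in }\Omega.
$$
Thus, within a class, the vacuum condition and the physical constraints hold uniformly and the boundary does not touch itself. Replacing $\vartheta$ by $2\vartheta$, and $\Kcal$ by a compact neighborhood in $\Ocal$, defines the enlarged class $\Ncal'$.

Given an integer $n$, we put
$$
m:=\alpha+n,\qquad a_0:=\tfrac{m-1}2,\qquad a_1:=\tfrac m2,\qquad \beta:=\min(2,3\kappa).
$$
With $\|\phi\|_{k,a}:=\|r^a\nabla^k\phi\|_{L^2(\Omega)}+\|\phi\|_{L^\infty(\Omega)}$, the energy norm and the control norm are
\begin{align*}
\Ecal&:=\|z\|_{n,a_1}^2+\sigma\big(\|r\|_{n,a_0}^2+\|s\|_{n,a_1}^2\big),\\
B&:=\|\nabla z\|_\infty+\sigma^{1/2}\big(1+\|\nabla s\|_\infty+\|r^{1/2}\nabla^2r\|_\infty\big).
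\end{align*}
A \emph{state} is a triple $(r,z,s)\in C^1(\overline\Omega)$ such that $r$ is the restriction of a profile to its positivity set $\Omega$, $(\eps,U)\in\Ocal$ on $\overline\Omega$, and $\Ecal<\infty$. States on domains $\Omega_k$ \emph{converge} to $(r,z,s)$ if their $C^1(\Omega_k)$ distance to a $C^1$ extension of $(r,z,s)$, with $r$ extended as a profile, tends to zero. A \emph{solution} is a continuous path of states, with $\Ecal$ locally bounded, which is $C^1$ in $(\tau,y)$ up to the boundary and satisfies \eqref{sys}. On a compact time interval every solution stays in some class.

\begin{theorem}[A priori estimates and uniform existence]\label{T1}
Let $\alpha>0$ and let $n>\alpha+5$ be an integer. There is a functional $E$ such that the following holds for every class $\Ncal$, with constants independent of $\eps$ and $\delta$.
\begin{enumerate}
\item[(i)] In $\Ncal$ one has $E\approx\Ecal$ and $B\lesssim\Ecal^{1/2}$. A solution which stays in $\Ncal$ on $[\tau_1,\tau_2]$ satisfies
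\begin{equation}\label{main}
E(\tau_2)\le E(\tau_1)\exp\int_{\tau_1}^{\tau_2}(CB-\beta)\,d\tau.
\end{equation}
\item[(ii)] A state in $\Ncal$ with $\Ecal\le E_0$, prescribed at any time, generates a unique solution on an interval whose length depends only on $\Ncal$ and $E_0$. In particular, a solution can be continued as long as it stays in a class and $\int B\,d\tau<\infty$.
\item[(iii)] Fix $\delta$. If $\eps_k\to\eps$ and the data converge with $\Ecal$ bounded, then the solutions and their control norms $B$ converge, uniformly on each compact interval on which the limiting solution exists.
\end{enumerate}
\end{theorem}

In the next statement we allow a wider notion of solution. A \emph{rough flow} is a bounded solution of \eqref{sys} which is $C^1$ in a spacetime region $\{r>0\}$ with Lipschitz lateral boundary, on which $r$ vanishes continuously. The region is assumed to be bounded on bounded time intervals.

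\begin{theorem}[Failure below the threshold]\label{T2}
Let $n$ be an integer with $\alpha+3\le n<\alpha+5$, let $\eps\in[0,1]$ and $\delta=1$, and let $(r_0,z_0,0)$ be a smooth state with $u=0$. For every $A>1$ and every compact set $\Kcal\subset\Ocal$ there are $\pi,V\in C_c^\infty(\Omega)$ with
$$
\|\pi\|_{n,a_0}+\|V\|_{n,a_1}+\|\nabla\pi\|_\infty+\|r_0\nabla V\|_\infty\le1/A
$$
such that no isentropic rough flow with data $(r_0+\pi,z_0+V,0)$ satisfies $(\eps,U)\in\Kcal$ and
\begin{equation}\label{false}
\|z\|_{n,a_1}+\|\nabla r\|_\infty+\|r\nabla z\|_\infty\le A\qquad\text{for }0\le\tau\le1/A.
\end{equation}
\end{theorem}

For $n>\alpha+4$, the left side of \eqref{false} is bounded by $C\Ecal^{1/2}$ in any class, by \eqref{emb} below. For instance, when $\gamma=5/3$ the uniform theory holds for $n\ge7$ and fails for $n=6$, while \cite{JLM} requires $12$ derivatives.

Outside Theorem~\ref{T2} and its proof, we always assume $n>\alpha+5$. We call a solution \emph{expanding} if it exists for all $\tau\geq 0$, $(\eps,U)$ stays in a compact subset of $\Ocal$, and, as $\tau\to\infty$, one has $B\to0$ and $\dd(r,w_\infty)\to0$ for some profile $w_\infty$.

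\begin{theorem}[Global expansion]\label{T3}
Let $\alpha>0$ be arbitrary.
\begin{enumerate}
\item[(i)] An expanding solution satisfies $\Ecal\lesssim(1+t)^{-\beta}$. The map $\eta/(1+t)$ converges in $C^1$ to an embedding $u_\infty$, and $|\del_t\eta-u_\infty|\lesssim(1+t)^{-3\kappa}$.
\item[(ii)] If the limiting solution in Theorem~\ref{T1}(iii) is expanding, then so is the $k$-th solution for large $k$. These solutions stay in one class and satisfy $\Ecal\lesssim(1+t)^{-\beta}$ uniformly in $k$.
\item[(iii)] Let $r_0$ be a profile, $\Omega_0=\{r_0>0\}$, and $\|r_0\|_{n,a_0}+\|(u_0,s_0)\|_{n,a_1}<\infty$. Assume that $u_0$ and all the maps $x\mapsto x+tu_0(x)$, $t\ge0$, are $C^1$ embeddings of $\overline{\Omega_0}$. Let $\eps_0\in[0,1]$ satisfy $\eps_0\|u_0\|_\infty<1$. Then there is $\delta_0>0$ such that the data $(q,u,s)=(\delta r_0,u_0,s_0)$ generate an expanding solution for all $0<\delta\le\delta_0$ and $0\le\eps\le\eps_0$.
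\end{enumerate}
\end{theorem}

The embedding assumption holds, for example, if $(u_0(x)-u_0(x'))\cdot(x-x')\ge c|x-x'|^2$ with $c>0$. The vorticity may be large, and the speed may be close to that of light.

The theorems rest on two lemmas. The first concerns the system with evaporation, in which the first equation of \eqref{sys} is replaced by
\begin{equation}\label{evap}
Dr+\kappa r\Theta=-\mu,\qquad 0<\mu<1.
\end{equation}

\begin{lemma}[Energy estimate]\label{L1}
Consider a smooth solution of the system with evaporation whose time slices have level $\lambda=\mu^3$, lie in $\Ncal'$, and satisfy $B\le B_0$. If $\mu$ is small in terms of $\Ncal$ and $B_0$, then $dE/d\tau\le(CB-\beta)E$, where $C$ depends only on $\Ncal$. Moreover, backward trajectories of $\xi$ remain in the fluid region.
\end{lemma}

The second lemma is a relative energy estimate in the spirit of Dafermos \cite{Da}. We modify the coefficients of \eqref{sys} away from the compact set under consideration, so that they become smooth compactly supported functions of $(\eps^2,U)$, defined also for $q<0$, with $\bb,\cc,\kk,K_1$ still vanishing at $\eps=0$. Let $(\bar r,\bar z,\bar s)$ be Lipschitz in $(\tau,y)$ for $y\in\RR^3$, with $\bar r_+$ of bounded support. Let $f_0,f_1,f_2$ be the left sides of \eqref{sys} evaluated on this triple. Given a rough flow, we extend it by $(0,\bar z,\bar s)$ outside the fluid, write $(r',z',s'):=(r-\bar r,z-\bar z,s-\bar s)$, and set
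\begin{gather*}
P:=r^\alpha-\bar r_+^\alpha,\qquad \Pi:=\frac{r^{\alpha+1}-\bar r_+^{\alpha+1}}{\alpha+1},\qquad\Psi:=r^\alpha r'-\Pi,\qquad Z:=Kz'+\sigma r\kk s',\\
\tilde e:=\sigma\Psi+\tfrac12r^\alpha\big(Z\cdot G^{-1}Z+\sigma s'^2\big),\qquad\Dcal:=\int_{\RR^3}\tilde e\,dy .
\end{gather*}

\begin{lemma}[Difference estimate]\label{L2}
Assume that $(\eps,U)\in\Kcal$ in the fluid, and that both triples, as well as $\nabla r$, $r\nabla z$, $r\nabla s$, $\nabla\bar r$, $\nabla\bar s$, are bounded by $A$. Let $\bar B:=\|\nabla\bar z\|_\infty+\sigma^{1/2}$. Then, with $C=C(\Kcal,A)$,
$$
\frac{d\Dcal}{d\tau}\le(C\bar B-\beta)\Dcal+C\int\Big(\sigma|Pf_0|+r^{\alpha/2}\tilde e^{1/2}\big(|f_1|+\sigma^{1/2}|f_2|\big)\Big)dy.
$$
\end{lemma}

The constant does not involve $\|\nabla z\|_\infty$. This is essential for Theorem~\ref{T2}.

\subsection{Hardy, embedding, and product inequalities}\label{SH}

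Given a profile $w$, cover $\{w=0\}$ by finitely many cylinders such that, on the double of each and after a rotation, $e\cdot\nabla w\ge2c>0$ for all unit vectors $e$ near $e_3$. Let $\dd(r,w)\le2\vartheta$ with $\vartheta=\vartheta(w)$ small. Then $w\ge-2\vartheta$ in $\Omega$ and $|w|\le2\vartheta$ on $\del\Omega$. In the cylinders we have $e\cdot\nabla r\ge c$, so a segment which starts in $\Omega$ in such a direction $e$ stays in $\Omega$. Hence $\Omega$ meets the connected set $\{w>2\vartheta\}$, and therefore contains it.

It follows that $\Omega$ is connected, that $\del\Omega$ is a uniformly Lipschitz graph in each cylinder, and that $r-\lambda\approx\dist(\cdot,\del\Omega)$. In addition, each $y\in\Omega$ is the vertex of a cone $C_y\subset\Omega$ of fixed aperture and height on which
\begin{equation}\label{cone}
r(y')\gtrsim r(y)+|y'-y|.
\end{equation}

\begin{lemma}\label{LH}
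Let $k\ge1$ and $a,a'\ge0$. Uniformly in $\Ncal'$ one has
\begin{align}
\|\phi\|_{k-1,a}&\lesssim\|\phi\|_{k,a+1}\qquad\text{if }a>0,\label{hardy}\\
\|r^{a'}\nabla^j\phi\|_\infty&\lesssim\|\phi\|_{k,a}\qquad\text{if }a'\le a,\ \ k-j-a+a'>\tfrac32,\label{emb}
\end{align}
and, for $j+l=k$,
\begin{equation}\label{prod}
\|r^{a+a'}\nabla^j\phi\,\nabla^l\psi\|_2\lesssim\|r^{a'}\phi\|_\infty\|\psi\|_{k,a}+\|\psi\|_\infty\|r^{a+a'}\nabla^k\phi\|_2 .
\end{equation}
If $F$ is smooth and $\phi$ takes values in a fixed compact set, then $\|F(\phi)\|_{k,a}\lesssim1+\|\phi\|_{k,a}$.
\end{lemma}

\begin{proof}
We argue pointwise, as in \cite{MS}. Sobolev's representation formula \cite[Chapter~4]{BS} gives, for $j<k$ and $0<\varrho\le1$,
\begin{equation}\label{rep}
|\nabla^j\phi(y)|\lesssim\varrho^{-j}\sup_{C_y}|\phi|+\int_{C_y\cap\{|y'-y|<\varrho\}}|y'-y|^{k-j-3}|\nabla^k\phi(y')|\,dy'.
\end{equation}
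Let $\Mcal$ be the Hardy--Littlewood maximal operator, acting on functions extended by zero. It is bounded on $L^2$.

Take first $\varrho=1$. By \eqref{cone} we have $r(y)^{a'}\lesssim r(y')^a|y'-y|^{a'-a}$, and the Cauchy--Schwarz inequality gives \eqref{emb}. Next, the kernel $|h|^{-2}r(y)^a(r(y)+|h|)^{-a-1}$ is radially decreasing in $h$ and has integral $4\pi/a$. Thus $r^a|\nabla^{k-1}\phi|\lesssim\|\phi\|_\infty+\Mcal(r^{a+1}\nabla^k\phi)$, which gives \eqref{hardy}.

Now let $\phi_0:=\|r^{a'}\phi\|_\infty$ and $\phi_1:=\phi_0+\Mcal(r^{a+a'}\nabla^k\phi)$. By \eqref{cone} and \eqref{rep},
$$
r^{a'}|\nabla^j\phi|\lesssim\varrho^{-j}\phi_0+\varrho^{k-j}r^{-a}\phi_1.
$$
The choice $\varrho^k=(r/\|r\|_\infty)^a\phi_0/\phi_1$ yields
$$
r^{a'+aj/k}|\nabla^j\phi|\lesssim\phi_0^{1-j/k}\phi_1^{j/k},
$$
and this is also true for $j=k$. Multiplying such inequalities, we obtain \eqref{prod} and, by the chain rule, the last assertion.
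\end{proof}

Fix $\nu\in(0,\frac12)$ with $2\nu<n-\alpha-5$. By \eqref{emb},
\begin{equation}\label{point}
\|\nabla\phi\|_\infty+\|r^{1-\nu}\nabla^2\phi\|_\infty\lesssim\|\phi\|_{n,a_1},\qquad\|r^{1/2-\nu}\nabla^2r\|_\infty\lesssim\|r\|_{n,a_0}.
\end{equation}
Since $\|r\|_\infty\approx1$, this proves $B\lesssim\Ecal^{1/2}$. We recall that, on a Lipschitz domain, a bound on $\dist(\cdot,\del\Omega)^{1-\nu'}\nabla\psi$ controls the H\"older seminorm of $\psi$ of order $\nu'\in(0,1)$. In particular, $\|\phi\|_{n,a_1}$ controls the $C^{1,\nu}(\overline\Omega)$ norm of $\phi$.

The equations, the identity $D\del_ir=-\del_i\xi\cdot\nabla r-\kappa\del_i(r\Theta)$, and \eqref{point} also give
\begin{equation}\label{drift}
|\xi|+|Dr|+|D\nabla r|+|DU|\lesssim\Ecal^{1/2}+\Ecal+\mu,
\end{equation}
with $\mu=0$ for \eqref{sys}. We shall integrate this along backward trajectories. As $\nabla w$ is uniformly continuous, $\dd(r,w)$ and the range of $U$ grow arbitrarily little on any time interval over which the integral of the right side is small enough.

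\subsection{Proof of Lemma~\ref{L1}}

We write $J$ and $I$ for strings of $n$ and $n-1$ indices, and introduce
$$
Q_J:=\del_Jr,\qquad T^j_J:=K^j_l\del_Jz^l+\sigma r\kk^j\del_Js,\qquad S_I:=T^j_{jI}.
$$
These tensors are symmetric in their lower indices. Their indices are raised, and their norms are taken, with $G=(G^{ij})$ as the inverse metric. The functional is
\begin{equation}\label{defE}
\begin{aligned}
E&:=\int_\Omega e\,dy+\|z\|_\infty^2+\sigma,\\
e&:=\sigma r^{m-1}|Q|^2+\kappa r^m\Big(\frac\alpha m|T|^2+\frac nm|S|^2\Big)+\sigma r^m|\nabla^ns|^2.
\end{aligned}
\end{equation}
Since $K$ is invertible, $E\approx\Ecal$ in $\Ncal'$.

\medskip\noindent\textbf{Step 1 - bounds for products.}
Let $H:=(\Ecal/\sigma)^{1/2}$ and $L:=1+\|\nabla z\|_\infty+\|\nabla s\|_\infty$, and let $F$ denote any smooth function of $(\eps^2,U)$. Then
$$
\sigma^{1/2}L+|\Theta|+|\nabla\xi|\lesssim B,\quad |\nabla F|\lesssim L,\quad|DF|+|\nabla K|\lesssim\sigma L,\quad L+\|F\|_{n,a_1}\lesssim H.
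$$
By \eqref{prod} and \eqref{point}, for $a\in\{a_0,a_1\}$,
\begin{equation}\label{c1}
\|r^a[\nabla^n,\phi]\nabla\psi\|_2\lesssim\|\nabla\phi\|_\infty\|\psi\|_{n,a}+\|\nabla\psi\|_\infty\|\phi\|_{n,a}.
\end{equation}
By \eqref{prod} applied to $\nabla r$ and $\phi$, and by \eqref{hardy}, we have for $k\in\{n-1,n\}$
\begin{equation}\label{c2}
\|r^{a_0}[\nabla^k,r]\phi\|_2\lesssim H\|\phi\|_\infty+\|\phi\|_{k-1,a_0},\qquad\|r\phi\|_{k,a_0}\lesssim H\|\phi\|_\infty+\|\phi\|_{k,a_1}.
\end{equation}
In particular $\|rF\|_{n,a_0}\lesssim H$ and $\|\xi\|_{n,a_1}\lesssim\sigma^{1/2}H$.

For $\psi\in\{v,s\}$ we decompose
$$
[\nabla^n,r^2F]\nabla\psi=r[\nabla^n,rF]\nabla\psi+[\nabla^n,r](rF\nabla\psi).
$$
We use \eqref{c1} for the first term. For the second we use both parts of \eqref{c2} and $\|F\nabla\psi\|_{n-1,a_1}\lesssim LH$. This gives
\begin{equation}\label{c3}
\|r^{a_0}[\nabla^n,r^2F]\nabla\psi\|_2\lesssim LH.
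\end{equation}
Finally, we apply \eqref{prod} to $\nabla^2r$ and $\nabla\psi$, with $k=n-2$, $a'=\frac12$, $a=a_1-1$, and then \eqref{hardy}. For $\psi\in\{z,\xi\}$ and $2\le j\le n$ we find
\begin{equation}\label{c4}
\|r^{a_0}\nabla^jr\,\nabla^{n+1-j}\psi\|_2\lesssim\|r^{1/2}\nabla^2r\|_\infty\,\sigma^{1/2}H+\|\nabla\psi\|_\infty H\lesssim BH.
\end{equation}

\medskip\noindent\textbf{Step 2 - the differentiated equations.}
Apply $\del_J$ to the equations for $z$ and $s$. The commutators $[\del_J,\xi]\nabla z$, $\sigma[\del_J,M]\nabla r$, and $[\del_J,\xi]\nabla s$ are estimated by \eqref{c1}. We also have $\|r\cc\|_{n,a_1}\lesssim H$, while $DK$ and $D(\sigma r\kk)$ are $O(\sigma L)$. Hence
\begin{equation}\label{eqT}
DT^j_J+T^j_J+\sigma G^{jl}\del_lQ_J=R_1,\qquad \sigma^{1/2}D\del_Js=R_2,
\end{equation}
with $\|r^{a_1}(R_1,R_2)\|_2\lesssim B\Ecal^{1/2}$.

Now apply $\del_J$ to \eqref{evap}. In $\del_J(\xi\cdot\nabla r)$ and $\del_J(r\dv z)$, the terms in which $r$ carries between $2$ and $n$ derivatives are covered by \eqref{c4}. The commutators coming from the rest of $r\Theta$ carry a factor $\sigma$, and are covered by \eqref{c3} and, for $r\bb\cdot\nabla r$, by \eqref{c1}. In the remaining terms, $\del_J\xi$ may be replaced by $\del_Jz$, because $\|r\cc\|_{n,a_0}\lesssim H$. In the terms containing $\nabla r$, we may then replace $\del_Jz$ by $T_J$, because the difference is $O(\sigma r)(|\nabla^nz|+|\nabla^ns|)$. The terms of order $n+1$ in $(z,s)$ add up to $\kappa r\del_jT^j_J$, up to $O(\sigma rL)(|\nabla^nz|+|\nabla^ns|)$. Using $\kappa\alpha=1$, we obtain
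\begin{equation}\label{eqQ}
DQ_J+\kappa\Big(r\del_jT^j_J+\alpha\,\del_jr\,T^j_J+\sum_{i\in J}\del_ir\,S_{J\setminus i}+\sigma r\bb\cdot\nabla Q_J\Big)=R_0,
\end{equation}
where the sum has $n$ terms and $\sigma^{1/2}\|r^{a_0}R_0\|_2\lesssim B\Ecal^{1/2}$.

\medskip\noindent\textbf{Step 3 - the cancellation.}
Write $\simeq$ for equality up to terms whose $L^1(\Omega)$ norm is $O(B\Ecal)$. All terms in which a derivative falls on $G$ or $\bb$ are of this kind. For example, $\|\sigma r^m|\nabla G||T||Q|\|_1\lesssim\sigma^{1/2}L\Ecal$. From \eqref{eqT}, its trace, \eqref{eqQ}, and the symmetry of $Q$, we get
\begin{align*}
\sigma r^{m-1}D|Q|^2&\simeq-2\kappa\sigma r^{m-1}\big(r\,\del_jT^j_J\,Q^J+\alpha\,\del_jr\,T^j_JQ^J+n\,\del_ir\,S_IQ^{iI}\big)\\
&\qquad-\dv(\kappa\sigma^2r^m\bb|Q|^2),\\
r^mD|T|^2&\simeq-2r^m|T|^2-2\sigma r^mT^j_J\,\del_jQ^J,\\
r^mD|S|^2&\simeq-2r^m|S|^2-2\sigma r^mS_I\,\del_iQ^{iI}.
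\end{align*}
Since partial derivatives commute, $\del_jT^j_{iI}-\del_iS_I=O(\sigma L)(|\nabla^nz|+|\nabla^ns|)$. As $m=\alpha+n$, we can therefore split
$$
\sigma r^m\del_jT^j_J\,Q^J\simeq\sigma r^m\Big(\frac\alpha m\,\del_jT^j_J\,Q^J+\frac nm\,\del_iS_I\,Q^{iI}\Big).
$$
With the coefficients chosen in \eqref{defE}, the terms containing $Q$ now add up to $-\dv\Phi$, where
$$
\Phi^j:=\kappa\sigma r^m\Big(\frac{2\alpha}mT^j_JQ^J+\frac{2n}mS_IQ^{jI}+\sigma\bb^j|Q|^2\Big).
$$
For the weights we have $D\sigma=-3\kappa\sigma$ and, since $\mu>0$, $Dr\le CBr$. Consequently
\begin{equation}\label{loc}
De+e\dv\xi+\dv\Phi\le-\beta e+R,\qquad\|R\|_1\lesssim B\Ecal.
\end{equation}

\medskip\noindent\textbf{Step 4 - the boundary terms.}
On $\{r=\lambda\}$ we have $Dr\le-\mu+C\lambda B_0\le-\mu/2$ for small $\mu$. Hence backward trajectories stay in the fluid region. The outward normal velocity of the boundary relative to $\xi$ equals $Dr/|\nabla r|\le-c\mu$, whereas $|\Phi|\lesssim\lambda^{1/2}e=\mu^{3/2}e$ on the boundary. The boundary terms in the integral of \eqref{loc} thus have a favorable sign, and
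$$
\frac d{d\tau}\int_\Omega e\,dy\le-\beta\int_\Omega e\,dy+CB\Ecal.
$$
Lastly, $D|z|^2\le-2|z|^2+C\sigma|z|$ along trajectories, and $\sigma\|z\|_\infty\le BE$. This handles the term $\|z\|_\infty^2$ and completes the proof. \qed

\subsection{Proof of Lemma~\ref{L2}}

The functions $\Psi$ and $Pr'$ are homogeneous of degree $\alpha+1$ in $(r,\bar r)$. Their quotient at $r=1$ is positive, with finite positive limits as $\bar r\to1$ and $\bar r\to\pm\infty$. Hence $\Psi\approx Pr'$. Together with direct computation and the boundedness of $r'$, this gives
\begin{equation}\label{alg}
\bar rP=\alpha\Pi-\Psi,\qquad rP=\alpha\Pi+O(\Psi),\qquad r^\alpha r'^2\lesssim\Psi.
\end{equation}
We also have $r\,\del\Psi/\del r=\alpha(\Psi+\Pi)$ and $\del\Psi/\del\bar r=-P$. Therefore
\begin{equation}\label{grad}
r\nabla\Psi=\alpha\Pi\nabla r'+O(\Psi),\qquad\nabla\Pi=r^\alpha\nabla r'+P\nabla\bar r.
\end{equation}
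With $\Delta:=|r'|+|z'|+|s'|$, it follows from \eqref{alg} and $|\Pi|\le r^\alpha|r'|+\Psi$ that
$$
r^\alpha(|z'|^2+\sigma\Delta^2)+\sigma|\Pi|\Delta+\sigma|P|(|r'|+r\Delta)\lesssim\tilde e.
$$

Bars will denote quantities evaluated on $(\bar r,\bar z,\bar s)$. On both sides of the free boundary we have $Dr=-\kappa r\Theta$ and $D\bar r=-\kappa\bar r\bar\Theta+(\xi-\bar\xi)\cdot\nabla\bar r+f_0$. Thus
$$
D\Psi+\Psi\dv\xi=\Psi(\dv\xi-\Theta-\kappa\bar\Theta)-\Pi(\Theta-\bar\Theta)-P(\xi-\bar\xi)\cdot\nabla\bar r-Pf_0.
$$
By assumption, $\nabla(rF(U))$ is bounded for each coefficient $F$. Hence
\begin{gather*}
\dv\xi-\Theta=O(\sigma),\qquad\bar\Theta=O(\bar B),\qquad\xi-\bar\xi=Z+\sigma\,O(|r'|+r\Delta),\\
\Theta-\bar\Theta=\dv Z+\sigma\bb\cdot\nabla r'+O(\bar B\Delta).
\end{gather*}
Using the first identity in \eqref{grad} for the term containing $\bb$, we find
\begin{equation}\label{d1}
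\sigma(D\Psi+\Psi\dv\xi)=-\sigma\Pi\dv Z-\sigma PZ\cdot\nabla\bar r-\dv(\kappa\sigma^2r\bb\Psi)-\sigma Pf_0+O(\bar B\tilde e).
\end{equation}

In the fluid, $Dr^\alpha+r^\alpha\dv\xi=O(\sigma r^\alpha)$ and $DU=O(\sigma)$. Subtracting the equations for the velocity and the entropy, we get
\begin{equation}\label{d2}
|DZ+Z+\sigma G\nabla r'|+\sigma^{1/2}|Ds'|\lesssim\bar B(|z'|+\sigma^{1/2}\Delta)+|f_1|+\sigma^{1/2}|f_2|.
\end{equation}
The kinetic part of $\tilde e$ therefore contributes the principal term $-\sigma r^\alpha Z\cdot\nabla r'$. By \eqref{grad}, it combines with the first two terms on the right of \eqref{d1} into $-\sigma\dv(\Pi Z)$. We conclude that
\begin{multline*}
\del_\tau\tilde e+\dv\big(\tilde e\,\xi+\sigma\Pi Z+\kappa\sigma^2r\bb\Psi\big)\\
\le(C\bar B-\beta)\tilde e+\sigma|Pf_0|+Cr^{\alpha/2}\tilde e^{1/2}\big(|f_1|+\sigma^{1/2}|f_2|\big)
\end{multline*}
almost everywhere. Since $\Psi+\Pi=r^\alpha r'$, the flux equals $\sigma\Psi\bar z+O(r+r^\alpha)$. So both $\tilde e$ and the flux are continuous across the Lipschitz free boundary, and integration produces no boundary term. \qed

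\subsection{Proof of Theorem~\ref{T1}}\label{SP}\mbox{}

\medskip\noindent\textbf{Step 1 - extension into the vacuum.}
Consider a solution on a compact interval, and put $\theta:=1$. For later use we also allow an expanding solution with $\Ecal\lesssim e^{-\beta\tau}$, and then put $\theta:=e^{-\beta\tau/2}$. In both cases $\nabla s$ is bounded, since $|D\nabla s|\lesssim B|\nabla s|$. We claim that the solution has a Lipschitz extension $(\bar r,\bar z,\bar s)$, bounded as in Lemma~\ref{L2}, such that $\bar r\le0$ outside the fluid and
\begin{equation}\label{ext}
\bar B\lesssim\theta,\qquad|f_0|+|f_2|\lesssim\theta\,\bar r_-,\qquad|f_1|\lesssim\theta\big(\bar r_-+(\sigma\bar r_-)^{1/2}\big).
\end{equation}

In a boundary cylinder the fluid is $\{y_3>\varphi(\tau,\hat y)\}$, where $\hat y=(y_1,y_2)$ and $\varphi\in C^1$. For $y$ with $d:=\varphi-y_3>0$, let $y^\circ:=(\hat y,\varphi)$ and $y^*:=(\hat y,2\varphi-y_3)$, and take the values $(-r,z,s)(y^*)$ at $y$. We patch these local extensions, and the constant $(-1,0,0)$ away from the fluid, by a partition of unity. In the expanding case the partition is taken independent of time for large $\tau$.

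Away from the fluid we have $\bar r_-\gtrsim1$ and all residuals are $O(\theta)$. Near the boundary, $\bar r\approx-d$, and the local extensions of $r,s$ differ by $O(d)$ and those of $z$ by $O(\theta d)$. Moreover $\bar\xi(y)=\xi(y^\circ)+O(\theta d)$. The boundary moves with $\xi$, that is, $\del_\tau\varphi+\xi\cdot\nabla\varphi=\xi_3$ at $y^\circ$. The chain rule then gives
$$
(\del_\tau+\bar\xi\cdot\nabla)\big(\phi(y^*)\big)=(D\phi)(y^*)+O(\theta d\,\|\nabla\phi\|_\infty),\qquad\phi\in\{r,z,s\}.
$$
The $C^{1/2}$ norm of $\nabla r$ is $O(\theta\sigma^{-1/2})$, and the tangential derivatives of $r$ vanish at $y^\circ$. Hence $\nabla\bar r(y)$ and $\nabla r(y^*)$ both equal $\nabla r(y^\circ)+O(\theta\sigma^{-1/2}d^{1/2})$. Inserting these relations in \eqref{sys} proves \eqref{ext}.

Where $\bar r<0$ we have $P=r^\alpha$ and $r^\alpha\bar r_-\le\Psi$. Thus the residuals \eqref{ext} contribute at most
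\begin{equation}\label{extc}
C\theta\,\Dcal+C\theta\,\Dcal^{1/2}\|r^{\alpha/2}\bar r_-\|_2
\end{equation}
in Lemma~\ref{L2}. On a compact interval this is $O(\Dcal)$. For two solutions with the same data we conclude that $\Dcal\equiv0$, which proves uniqueness.

\medskip\noindent\textbf{Step 2 - approximate solutions.}
Take data in $\Ncal$ with $\Ecal\le E_0$, and let $\lambda=\mu^3$. We approximate the data in $H^n(\{r>\lambda/2\})$ by smooth functions, and restrict them to the set where the new $r$ exceeds $\lambda$. This can be done so that $E$ and $\dd(r,w)$ increase by $o(1)$ as $\mu\to0$.

For $r>0$, the system with evaporation is symmetric hyperbolic, with the symmetrizing form $\sigma r'^2+\kappa r(Z\cdot G^{-1}Z+s'^2)$. We use Kato's theorem \cite{Ka}, localized by finite speed of propagation. It states that smooth data on an open set $O$, bounded in $H^n(O)$ and with values in a compact subset of the region of hyperbolicity, generate a smooth solution over any $O'\Subset O$. The time of existence depends only on these bounds and on $\dist(O',\del O)$.

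Extend the data by Stein's operator \cite[Chapter~VI]{St}, which is bounded on all Sobolev spaces of a Lipschitz domain. In a thin outer collar of $\Omega$ we then have $\lambda/2<r<\lambda$. We solve there and in $\Omega$ for a short time, and keep only the region $\{r>\lambda\}$. For fixed $\mu$ and $\delta$, this step can be repeated with a fixed step length as long as the slices stay in $\Ncal'$ and $E$ stays bounded.

Lemma~\ref{L1} gives $dE/d\tau\le CE^{3/2}$, and \eqref{drift} controls $\dd(r,w)$ and $U$. By a continuity argument, for all small $\mu$ the approximate solution exists in $\Ncal'$, with $E$ bounded, for a time depending only on $\Ncal$ and $E_0$.

\medskip\noindent\textbf{Step 3 - compactness.}
Fix $\delta$, and consider a sequence of exact solutions, or of approximate ones with $\mu\to0$, which lie in $\Ncal'$ with $\Ecal$ bounded on a compact interval. They are bounded in $C^{1,\nu}$ in space and, by the equations, are uniformly Lipschitz in time. By interpolation and the equations, all their first derivatives are uniformly H\"older continuous in $(\tau,y)$. The boundaries are uniformly Lipschitz graphs. Hence a subsequence converges in $C^1$, and weakly in $H^n_{\rm loc}$ at each time, to a solution, and $E$ is lower semicontinuous along it. Second derivatives converge locally uniformly in the interior, and $r^{1/2}|\nabla^2r|\lesssim r^\nu$ by \eqref{point}. So $B$ converges uniformly. For the same reason, $B$ is continuous in time along any solution.

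Applied to Step 2, this proves existence, and \eqref{main} when $\tau_1$ is the initial time and $\tau_2-\tau_1$ is small. By uniqueness we can restart any solution at any time. This gives (i) and (ii).

\medskip\noindent\textbf{Step 4 - continuous dependence.}
Let the limiting solution exist on $[0,\tau_*]$, and choose a class $\Ncal$ which contains a neighborhood of its path. Let $\tau_k\le\tau_*$ be the largest time up to which the $k$-th solution stays in $\Ncal$ with $B_k\le1+\sup B$. By \eqref{main} and Step 2, this solution lies in $\Ncal'$ with bounded energy for a fixed time beyond $\tau_k$. By Step 3 and uniqueness, the states and $B_k$ converge uniformly on $[0,\tau_k]$. Hence $\tau_k=\tau_*$ for large $k$, which proves (iii). \qed

\subsection{Proof of Theorem~\ref{T2}}

We place a thin vortex tube at a small distance from the boundary. Its differential rotation winds up the axial velocity. This mechanism was used by X.~Luo \cite{XL}, with a vortex ring, for incompressible fluids.

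\medskip\noindent\textbf{Step 1 - the vortex.}
Let $(\varrho,\varphi,X_3)$ be cylindrical coordinates for $X\in\RR^3$, and let $\zeta:=X_3/N$ with $N\ge1$. Fix a nonzero function $h(\varrho,\zeta)$ in $C_c^\infty((1,2)\times(0,1))$. For $0\le T\le T_0$, put $\psi:=h\sin(\varphi-Th)$ and
$$
\Vcal:=(h-N^{-1}\del_\zeta\psi)(-X_2,X_1,0)+\del_\varphi\psi\,e_3,\qquad\Pcal:=-\int_\varrho^\infty h(\varrho',\zeta)^2\varrho'\,d\varrho'.
$$
Both are smooth and supported in the tube $\{\varrho\le2,\ 0\le\zeta\le1\}$, with derivatives bounded independently of $N$. Since $(\del_T+h\del_\varphi)\psi=0$, we have
\begin{equation}\label{vortex}
\dv\Vcal=0,\qquad|\del_T\Vcal+\Vcal\cdot\nabla\Vcal+\nabla\Pcal|\le C(T_0)/N.
\end{equation}
Moreover $\Vcal_3=h\cos(\varphi-Th)$. For large $T_0$ this gives
\begin{equation}\label{grow}
\|\del_\varrho^n\Vcal_3(T_0)\|_{L^2(d\varrho\,d\varphi\,d\zeta)}\ge cT_0^n.
\end{equation}

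\medskip\noindent\textbf{Step 2 - the approximate solution.}
Let $(r_b,z_b,0)$ be the solution with the unperturbed data, given by Theorem~\ref{T1} at an order so high that $n$ derivatives are bounded. We extend it as in Step 1 of Section~\ref{SP}. For small $d>0$, define $\ell$ and $\Lambda$ by
\begin{equation}\label{scale}
d^{a_1+1}\ell^{3/2-n}N^{1/2}=1/T_0,\qquad\Lambda:=d/\ell.
\end{equation}
Then $\ell$ is proportional to $d^{(\alpha+n+2)/(2n-3)}$. The exponent exceeds $1$ because $n<\alpha+5$, and is less than $2$ because $n\ge\alpha+3$. Thus $\Lambda\to\infty$ and $d\Lambda\to0$ as $d\to0$. Below, $O(\cdot)$ and $o(1)$ refer to this limit with $T_0$ and $N$ fixed.

Let $y_d(\tau)$ be a background trajectory starting at a point where $r_0=d$. With $X:=(y-y_d(\tau))/\ell$ and $T:=\Lambda\tau\le T_0$, set
$$
V:=d\,(d/r_b)^\alpha\,\Vcal(T,X),\quad\pi:=d^2\omega(0,0)\Pcal(X),\quad(\bar r,\bar z,\bar s):=(r_b+\pi,z_b+V,0).
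$$
On the tube $r_b=d(1+o(1))$. At $\tau=0$, \eqref{scale} gives $\|V\|_{n,a_1}\le C/T_0+o(1)$, with $C$ independent of $T_0$ and $N$. The other three norms in the theorem are $o(1)$. So the perturbation is as small as required when $T_0$ is large and $d$ is small.

We compute the residuals on the tube. There $\bar\xi=\xi_b+V+O(d^2)$ and $\sigma\bar M=\omega(0,0)^{-1}I+o(1)$. The background material derivatives of $X$ and of $d/r_b$ are $O(1)$. Subtracting the background equations, we find
\begin{align*}
f_1&=d\Lambda\big(\del_T\Vcal+\Vcal\cdot\nabla\Vcal+\nabla\Pcal+o(1)\big),\\
f_0&=V\cdot\nabla r_b+\kappa r_b\dv V+O(d^2\Lambda)=O(d^2\Lambda).
\end{align*}
The last equality holds because $\dv(r_b^\alpha V)=0$. Off the tube, the residuals are those of \eqref{ext}.

\medskip\noindent\textbf{Step 3 - comparison.}
Suppose that, for all $N$ and all small $d$, a rough flow with these data satisfies \eqref{false} and $(\eps,U)\in\Kcal$. Then Lemma~\ref{L2} applies, with $\Dcal(0)=0$ and $\bar B\le C(T_0)\Lambda$. Distinguishing the cases $r\le2\bar r$ and $r>2\bar r$, and using $\Psi\approx Pr'$, we have on the tube
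$$
|P|\lesssim d^{(\alpha-1)/2}\Psi^{1/2}+\Psi/d,\qquad r^{\alpha/2}\lesssim d^{\alpha/2}+(\Psi/d)^{1/2}.
$$
Let $\Dcal_0:=d^{\alpha+2}\ell^3N$. By \eqref{vortex} and \eqref{extc},
$$
\frac{d\Dcal}{d\tau}\le C\Lambda\Dcal+C\Lambda\big(N^{-1}+o(1)\big)(\Dcal_0\Dcal)^{1/2},
$$
where $C$ depends on $T_0,A,\Kcal$ but not on $N$. At the time $\tau=T_0/\Lambda<1/A$ we therefore have
$$
\Dcal\le C\big(N^{-1}+o(1)\big)^2\Dcal_0.
$$

At this time $r\ge d/2$ on the tube. Otherwise the Lipschitz bound would give $r\le2d/3$ on the whole tube, and then $\Dcal\gtrsim\Dcal_0/d$. Consider $\mathcal W:=(z-z_b)_3/d$ as a function of $(\varrho,\varphi,\zeta)$ with $1<\varrho<2$ and $0<\zeta<1$. We obtain $\|\mathcal W-\Vcal_3(T_0)\|_{L^2}\le C/N+o(1)$.

Now let $N\to\infty$, with $d\to0$ fast enough. Then $\mathcal W\to\Vcal_3(T_0)$ in $L^2$, and so $\liminf\|\del_\varrho^n\mathcal W\|_{L^2}\ge cT_0^n$ by \eqref{grow}. On the other hand, \eqref{scale} and \eqref{false} give
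$$
T_0^{-1}\|\del_\varrho^n\mathcal W\|_{L^2}\lesssim d^{a_1}\|\nabla^n(z-z_b)\|_{L^2(\text{tube})}\lesssim A+1,
$$
with constants independent of $T_0$. This is a contradiction for large $T_0$. \qed

\subsection{Proof of Theorem~\ref{T3}}\mbox{}

\medskip\noindent\textbf{Step 1 - decay.}
An expanding solution stays in one class. Since $B\to0$, \eqref{main} shows that $E$ decays exponentially. Then $B\lesssim E^{1/2}$ is integrable, and \eqref{main} gives $E\lesssim e^{-\beta\tau}$. Thus the Lipschitz norm of $\xi$ is integrable in time, and $Y$ converges in $C^1$ to a bi-Lipschitz map $u_\infty$. Since $Dv$ and $u-v$ are $O(\sigma)$, the velocity $\del_t\eta$ converges at the rate $(1+t)^{-3\kappa}$, and its limit must be $u_\infty$. This proves (i).

\medskip\noindent\textbf{Step 2 - stability.}
Choose a class $\Ncal$ which has $w_\infty$ among its profiles and contains a neighborhood of the whole limiting path. Suppose that another solution satisfies, at some time $\tau_*$, the bounds $\dd(r,w_\infty)\le\vartheta(w_\infty)/2$ and $E\le e_0$, and that its values $(\eps,U)$ are close to those of the limiting solution.

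Let $e_0$ be small in terms of $\Ncal$. As long as the solution stays in $\Ncal$ with $E\le 2e_0$, we have $CB\le\beta/2$, and hence $E\le e_0e^{-\beta(\tau-\tau_*)/2}$. The time integral of the right side of \eqref{drift} is then $O(e_0^{1/2})$. So the solution never leaves $\Ncal$, and it is global by Theorem~\ref{T1}. As in Step 1, $Y$ converges in $C^1$ to an embedding. By \eqref{drift}, $r\circ Y$ and $(\nabla r)\circ Y$ converge uniformly. The limit of $r$ is within $\vartheta(w_\infty)$ of $w_\infty$, and therefore extends to a profile. Hence the solution is expanding.

Since $B\to0$ for the limiting solution, we can fix $\tau_*$ so large that
$$
\sup_kE_k(0)\,\exp\int_0^{\tau_*}(CB-\beta)\,d\tau\le e_0/2,\qquad\dd(r(\tau_*),w_\infty)\le\vartheta(w_\infty)/4.
$$
By Theorem~\ref{T1}(iii) and \eqref{main}, the $k$-th solution meets the above conditions at $\tau_*$ when $k$ is large. All constants are uniform in $k$, which proves (ii).

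\medskip\noindent\textbf{Step 3 - small densities.}
It suffices to show that, along any sequence with $\delta_k\to0$ and $\eps_k\to\eps\le\eps_0$, the solutions are eventually expanding. Their initial energies are bounded by Lemma~\ref{LH}. As the limiting path we take the free streaming
$$
Y_*:=e^{-\tau}x+(1-e^{-\tau})u_0,\qquad z_*\circ Y_*:=e^{-\tau}(u_0-x),\qquad r_*\circ Y_*:=r_0(\det\nabla Y_*)^{-\kappa},
$$
with $U_*\circ Y_*:=(0,u_0,s_0)$ and $B_*:=\|\nabla z_*\|_\infty$. By assumption $Y_*$ is an embedding for each $\tau\in[0,\infty]$, and $r_0|\nabla^2u_0|\lesssim r_0^\nu$ by \eqref{point}. Hence each $r_*(\tau)$ extends to a profile, the path $r_*$ is continuous on $[0,\infty]$, and $B_*\lesssim e^{-\tau}$.

The argument of Step 2 applies once we know that $r_k$, $U_k$, and $B_k$ converge to this path on each interval $[0,\tau_*]$. Define $\tau_k$ as in Step 4 of Section~\ref{SP}. It is enough to prove the convergence on $[0,\tau_k]$, where $\Ecal_k$ is bounded by \eqref{main}.

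On that interval $Dv_k=O(\delta_k)$. Hence $\del_\tau Y_k+Y_k=u_0+O(\delta_k)$, and $(Y_k,\del_\tau Y_k)\to(Y_*,\del_\tau Y_*)$ uniformly. The norms $\|\xi_k\|_{n,a_1}$ are bounded, and $r_k\circ Y_k\approx r_0$. By \eqref{point} and the flow equation, $Y_k$ and $\del_\tau Y_k$ are bounded in $C^{1,\nu}(\overline{\Omega_0})\cap C^3_{\rm loc}(\Omega_0)$, and their second derivatives are $O(r_0^{\nu-1})$. By interpolation they converge in $C^1$, and $r_0\nabla^2Y_k$ converges uniformly.

Since $|D\nabla s_k|\lesssim B_k|\nabla s_k|$, the gradients $\nabla s_k$ are bounded. It follows that $\xi_k-z_k\to0$ in $C^1$, that $U_k\circ Y_k\to(0,u_0,s_0)$ in $C^1$, and that $\|\nabla z_k\|_\infty\to B_*$. By \eqref{mass}, $r_k\circ Y_k\to r_*\circ Y_*$ in $C^1$.

It remains to treat the last term of $B_k$. By \eqref{point}, $\sigma_k^{1/2}r_k^{1/2}|\nabla^2r_k|\lesssim r_k^\nu$. On each set $\{r_k\ge c\}$, both $\nabla r_k$ and $\sigma_k^{1/2}\nabla^3r_k$ are bounded, so that $\sigma_k^{1/2}|\nabla^2r_k|\lesssim_c\sigma_k^{1/4}$ by interpolation. Therefore $B_k\to B_*$, and (iii) follows. \qed

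\section{Concluding observations}\label{S4}

\subsection{The limit of infinite light speed}

We now answer the question on the limit $\eps\to0$ raised in \cite[Section~4.2]{JLM}.

\begin{theorem}[Non-relativistic limit]\label{T4}
Let $n>\alpha+5$. Fix data $(q_0,u_0,s_0)$ which define a state for $\eps=0$, and suppose that the corresponding solution exists for $0\le t\le T$. Then, for small $\eps$, the relativistic solution with the same data exists on this interval, and the flow maps satisfy
$$
\sup_{0\le t\le T}\big\|q_0^{\alpha/2}(\del_t\eta^\eps-\del_t\eta^0)\big\|_{L^2(\Omega_0)}\le C\eps^2.
$$
If the non-relativistic solution is expanding, the same holds on $0\le t<\infty$.
\end{theorem}

\begin{proof}
The initial modified velocities are $u_0+O(\eps^2)$ in the norm $\|\cdot\|_{n,a_1}$. Existence and uniform bounds thus follow from Theorems~\ref{T1}(iii) and~\ref{T3}(ii). We apply Lemma~\ref{L2} to the relativistic solution, taking for $(\bar r,\bar z,\bar s)$ the extension of the non-relativistic one from Section~\ref{SP}. Then $\Dcal(0)\lesssim\eps^4$.

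Besides \eqref{ext}, the residuals contain $O(\eps^2\sigma|\bar r|)$ in $f_0$ and $O(\eps^2\sigma)$ in $f_1,f_2$. By \eqref{alg} we have $|\bar rP|\lesssim r^\alpha|r'|+\Psi$. So these terms contribute at most $C\theta(\Dcal+\eps^2\Dcal^{1/2})$.

Let $F:=\|r_0^{\alpha/2}(Y^\eps-Y^0)\|_{L^2(\Omega_0)}$. Since $\bar r$ is Lipschitz and $\bar r\circ Y^0\ge0$, the change of variables \eqref{mass} gives $\|r^{\alpha/2}\bar r_-\|_2\lesssim F$. In addition,
$$
\del_\tau(Y^\eps-Y^0)=z'\circ Y^\eps+(\bar z\circ Y^\eps-\bar z\circ Y^0)+O(\eps^2\sigma).
$$
Using \eqref{extc}, we obtain
\begin{align*}
\frac d{d\tau}\Dcal^{1/2}&\le\Big(C\theta-\frac\beta2\Big)\Dcal^{1/2}+C\theta(F+\eps^2),\\
\frac{dF}{d\tau}&\le\big\|r_0^{\alpha/2}\del_\tau(Y^\eps-Y^0)\big\|_2\le C\Dcal^{1/2}+C\theta(F+\eps^2).
\end{align*}
For small $c>0$, the quantity $\Dcal^{1/2}+cF+\eps^2$ thus grows at a relative rate $O(\theta)$, and $\theta$ is integrable on the interval considered. Hence $\Dcal^{1/2}+F\lesssim\eps^2$. Since $\del_t\eta=Y+\del_\tau Y$, the result follows.
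\end{proof}

\subsection{Global flows of large density}

For $\eps=0$, $s=0$, and any constant $q_*>0$, consider the isotropic affine motion \cite{Si}
$$
\eta=R(t)x,\qquad q=q_*R^{-3\kappa}\Big(1-\frac{|x|^2}{R^2}\Big),\qquad\omega(0,0)R''=2q_*R^{-3\kappa-1},
$$
with $R(0)=1$ and $R'(0)$ arbitrary. Conservation of energy for this equation shows that $R'$ has a finite positive limit, so the solution is expanding. For small $\eps$, Theorem~\ref{T3}(ii) therefore provides global relativistic solutions near it. They need not be symmetric, their density need not be small, and they may contract initially.

\subsection{Remaining questions}

When $\alpha$ is an integer, Theorems~\ref{T1} and~\ref{T2} leave the order $n=\alpha+5$ undecided. Our counterexample relies on vorticity and says nothing about irrotational flows. Finally, we have treated only integer orders, and continuity of the solution in $C^1$. For $p=\rho^\gamma$ and fixed light speed, fractional orders and continuity in the top norm are established in \cite{DIT}; we have not extended these two features to the present setting.

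\end{document}
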